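# Excited States of Ising Ferromagnets by Monte Carlo in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stochastic versions of the power method reach subdominant eigenvalues only when good trial states are supplied, and their noise grows exponentially with the projection time. We give a Monte Carlo method that needs no trial states and prove that it runs in polynomial time for Ising ferromagnets on arbitrary graphs. For a zero-field transfer matrix of $n$ spins, all levels up to a fixed multiple of the gap are obtained to relative accuracy $\epsilon$ in time polynomial in $n$, the correlation length and $1/\epsilon$. Nothing is assumed about the spacing of these levels, and the critical point is covered in every dimension. We also treat nonzero fields and the transverse-field Ising Hamiltonian.

## I. Introduction

Free energies, correlation lengths and excitation energies are determined by the leading eigenvalues of matrices whose order grows exponentially with the size of the system. Nightingale and Umrigar [1] presented the Monte Carlo methods for such problems as versions of the power method. For the dominant eigenvalue of a nonnegative matrix, these methods work with positive weights. The other eigenvectors change sign, and for them Ref. [1] describes the correlation function method [2,3], in which one propagates a set of trial states and solves a generalized eigenvalue problem. Longer propagation reduces the bias, but the noise grows exponentially. Success therefore depends on trial states that nearly span the desired eigenstates.

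The analysis of correlation functions has since been improved, notably by Lanczos and filtered Rayleigh–Ritz methods [4], and particle estimators of excited states have been studied rigorously [5]. To our knowledge, none of these comes with a running time polynomial in the system size for interacting models up to a critical point.

Such guarantees do exist for ferromagnets, for quantities that are sums of positive terms. Jerrum and Sinclair [6] approximate the partition function, and hence the dominant eigenvalue. Bravyi, and Bravyi and Gosset [7], do the same for ground-state energies of quantum ferromagnets. Goldberg and Jerrum [8] approximate two-spin correlations, which gives access to the lowest spin-flip-odd level in zero field. Extracting higher levels from such data is an ill-conditioned Laplace inversion. For general sign-free Hamiltonians, levels other than the lowest can be QMA-hard to compute [9].

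Here we extend the polynomial guarantee from the dominant eigenvalue to the low-lying spectrum. Section II reduces the problem to an overlap matrix of randomly drawn states. Random bases go back to the "Monte Carlo Hamiltonian" of Ref. [10], and the states we draw are White's typical thermal states [11]. Section III shows that all the overlaps can be computed efficiently in a suitable representation. Section IV bounds the density of states of an arbitrary ferromagnet, which keeps the projection time short. Section V assembles the algorithm.

Running times count arithmetic operations. The notation $\mathrm{poly}(\cdot)$ stands for a fixed polynomial that does not depend on the couplings.

### A. Transfer Matrices

Let $S=(s_1,\dots,s_n)$, with $s_i=\pm1$, be the state of one slice of a lattice. We consider

$$T(S'|S)=\exp\Big[\tfrac12U(S')+\sum_iK_is_i's_i+\tfrac12U(S)\Big],\qquad U(S)=\sum_{i<j}J_{ij}s_is_j+\sum_ih_is_i, \tag{1}$$

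with arbitrary $J_{ij}\ge0$, $h_i\ge0$ and $K_i>0$. This matrix is positive definite. Its eigenvalues, listed with multiplicity, are $\lambda_0>\lambda_1\ge\lambda_2\ge\cdots$. The *levels* are $\Delta_j=\ln(\lambda_0/\lambda_j)$, and the correlation length is $\xi=1/\Delta_1$.

**Theorem 1.** *There is a Monte Carlo algorithm that takes as input the couplings, an index $j\ge1$ and $\epsilon,\alpha\in(0,1)$. With probability at least $1-\alpha$ it returns each of $\Delta_1,\dots,\Delta_j$ with error at most $\epsilon\Delta_1$, in time polynomial in $n$, $1/\epsilon$, $\ln(1/\alpha)$ and the following quantities.*

*(a) If all $h_i=0$: $\ \xi$, $e^{\Delta_j}$ and $(2n)^{\Delta_j/\Delta_1}$.*

*(b) If all $h_i\ge h>0$: $\ 1/\ln\cosh h$, $e^{\Delta_j}$ and $(2n)^{\Delta_j/\ln\cosh h}$.*

*In particular, take the zero-field nearest-neighbor model in $d\ge2$ dimensions, at a fixed coupling up to and including the critical one. Let the cross section be a box of side $L$ with free boundaries. For fixed $\kappa$, all levels $\Delta_j\le\kappa\Delta_1$ are obtained in time polynomial in $L$, $1/\epsilon$ and $\ln(1/\alpha)$.*

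### B. Quantum Systems

Our second example is the Hamiltonian

$$\mathcal H=-\sum_{i<j}J_{ij}Z_iZ_j-\sum_i\Gamma_iX_i,\qquad J_{ij}\ge0,\quad \Gamma_i>0, \tag{2}$$

where $X_i$ and $Z_i$ are Pauli matrices. Let $E_0<E_1\le\cdots$ be its eigenvalues, and set $\gamma=E_1-E_0$ and $\Lambda=\sum_{i<j}J_{ij}+\sum_i\Gamma_i$.

**Theorem 2.** *Let $\kappa\ge1$. At most $(4n)^{6\kappa}$ eigenvalues satisfy $E_j-E_0\le\kappa\gamma$. Given such an index $j$ and a number $0<\gamma_0\le\gamma$, each of $E_1-E_0,\dots,E_j-E_0$ can be computed with error at most $\epsilon\gamma$, with probability at least $1-\alpha$, in time $\mathrm{poly}\big((2n)^\kappa,\Lambda/\gamma_0,1/\epsilon,\ln(1/\alpha)\big)$.*

An exponent proportional to $\kappa$ cannot be avoided, since $n$ identical uncoupled spins have at least $\binom n\kappa$ such levels for integer $\kappa$.

## II. The Stochastic Basis

We first describe the mathematical idea, for any positive definite matrix $G$ and any orthonormal basis $|A\rangle$. For a projection time $t$, the matrix $\rho=G^t/\mathrm{Tr}\,G^t$ has eigenvalues

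$$p_j(t)=\frac{e^{-t\Delta_j}}{\sum_ie^{-t\Delta_i}}, \tag{3}$$

which we call the Boltzmann weights. Define probabilities and unit vectors by

$$P(A)=\frac{G^t(A|A)}{\mathrm{Tr}\,G^t},\qquad |\phi_A\rangle=\frac{G^{t/2}|A\rangle}{\sqrt{G^t(A|A)}}. \tag{4}$$

Inserting the resolution of the identity between two factors $G^{t/2}$ gives

$$\rho=\sum_AP(A)\,|\phi_A\rangle\langle\phi_A|.$$

Draw $A_1,\dots,A_M$ independently from $P$, and let $\rho_M=M^{-1}\sum_a|\phi_{A_a}\rangle\langle\phi_{A_a}|$. The terms of this average are independent, with mean $\rho$ and Hilbert–Schmidt norm one. Therefore

$$\mathrm E\,\|\rho_M-\rho\|_{\rm HS}^2\le 1/M, \tag{5}$$

whatever the order of $G$. Estimates of this kind are standard for kernel matrices [12].

If $\Phi$ is the matrix with columns $\phi_{A_a}$, then $\rho_M=\Phi\Phi^{\mathsf T}/M$. Its nonzero eigenvalues are those of $O/M$, where $O=\Phi^{\mathsf T}\Phi$ is the $M\times M$ overlap matrix

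$$O_{ab}=\frac{G^t(A_a|A_b)}{\sqrt{G^t(A_a|A_a)\,G^t(A_b|A_b)}},\qquad |O_{ab}|\le1. \tag{6}$$

Suppose that $\hat O$ is symmetric and agrees with $O$ entrywise to within $\delta'$. Then $\|\hat O-O\|/M\le\delta'$. Let $\hat p_j$ be the eigenvalues of $\hat O/M$ in decreasing order, continued by zeros. Two applications of Weyl's inequality give

$$\max_j|\hat p_j-p_j(t)|\le\|\rho_M-\rho\|_{\rm HS}+\delta'. \tag{7}$$

In the correlation function method the overlap matrix has to be inverted. Here it is only diagonalized, so nearly dependent states and nearly degenerate levels do no harm. The signs of the excited states never enter the sampling.

## III. Monte Carlo Evaluation of the Overlaps

To use Eq. (7) we must sample $P$ and evaluate $G^t(A|B)$. In the spin basis this matrix element is a partition function with boundary fields of both signs, to which the algorithm of Ref. [6] does not apply. We therefore change the representation.

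### A. Graphical Expansion

For $A\subseteq\{1,\dots,n\}$, let $|A\rangle$ be the function $2^{-n/2}\prod_{i\in A}s_i$. These functions form an orthonormal basis. Multiplication by $s_i$ maps $|A\rangle$ to $|A\oplus\{i\}\rangle$, where $\oplus$ is the symmetric difference.

Write $T=e^{U/2}Ve^{U/2}$, and set $x_{ij}=\tanh J_{ij}$, $y_i=\tanh K_i$ and $\mu_i=\tanh h_i$. A set used as a subscript denotes a product, as in $y_A=\prod_{i\in A}y_i$. Up to positive constants, $V$ is the diagonal matrix $D$ with entries $y_A$, and $e^U$ is

$$W=\prod_{i<j}(1+x_{ij}s_is_j)\prod_i(1+\mu_is_i).$$

Hence $G=D^{1/2}WD^{1/2}$ has the same levels as $T$.

For an edge set $F$, let $\partial F$ be its set of vertices of odd degree. Expanding the products gives

$$W(B|A)=\sum_Fx_F\,\mu_{\partial F\oplus A\oplus B},$$

where $F$ runs over the sets of bonds within one slice.

For any graph with edge weights $x_e\in(0,1]$, vertex weights $\mu_v\in[0,1]$ and a set $R$ of *sources*, define

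$$w(\eta)=x_\eta\,\mu_{\partial\eta\oplus R},\qquad \Xi(R)=\sum_\eta w(\eta), \tag{8}$$

where $\eta$ runs over all edge sets.

Let $t\ge3$, and take the slab of $t$ slices, with weights $x_{ij}$ within slices and $y_i$ between them. In the product $G^t=D^{1/2}WDW\cdots WD^{1/2}$, each intermediate basis state is a set of edges joining two consecutive slices. Thus

$$G^t(B|A)=\sqrt{y_Ay_B}\;\Xi_{AB}, \tag{9}$$

where $\Xi_{AB}$ is the sum (8) with sources $A$ in the first slice and $B$ in the last. In particular, $O_{ab}=\Xi_{A_aA_b}/(\Xi_{A_aA_a}\Xi_{A_bA_b})^{1/2}$.

Now close the slab into a ring by adding $n$ edges of weights $y_i$, and take $R=\emptyset$. The edge sets that use exactly the closing edges in $A$ have total weight $y_A\Xi_{AA}=G^t(A|A)$. We can therefore sample $P$ by sampling $\eta$ on the ring and reading off its closing edges.

### B. Metropolis Method

**Lemma.** *Suppose that $\mu_v\ge\mu>0$ at every vertex. For any source set $R$, one can sample $w/\Xi$ to within $\delta$ in total variation. One can also estimate $\Xi(R)$ to within a factor $e^{\pm\delta}$ with failure probability at most $\delta$. Both take time polynomial in the size of the graph, $1/\mu$ and $1/\delta$.*

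For $R=\emptyset$ this is the theorem of Jerrum and Sinclair [6], and their method is known to extend to other parity constraints [13]. We give the argument in full, since it is essential that the bound does not depend on $R$.

*Proof.* Let there be $m$ edges, and put $\pi=w/\Xi$. Propose to flip each edge with probability $1/2m$, and accept by the Metropolis rule. The stationary flow across a move $\eta\to\eta'$ is $\min[\pi(\eta),\pi(\eta')]/2m$.

To join two edge sets $I$ and $F$, decompose $I\oplus F$ into edge-disjoint trails by a fixed rule that depends only on $I\oplus F$. Each trail is either closed or joins two vertices of $\partial(I\oplus F)$. Flip the edges in order, one trail after another.

At any stage let $Q$ be the set flipped so far. The current state is $\eta=I\oplus Q$, and we put $\bar\eta=F\oplus Q$. Each edge occurs equally often in the pairs $(I,F)$ and $(\eta,\bar\eta)$, so $x_Ix_F=x_\eta x_{\bar\eta}$. For the vertex factors there are three cases.

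1. At a vertex of $\partial(I\oplus F)$, the two members of either pair have opposite parity. Both pairs contain exactly one factor $\mu_v$.
2. At any other vertex outside $\partial Q$, all four sets have the same parity, and the factors agree.
3. The remaining vertices are ends of the partly flipped trail. There are at most two of them, and each changes the product by a factor between $\mu^2$ and $\mu^{-2}$.

None of this depends on $R$, and we obtain

$$\pi(I)\pi(F)\le\mu^{-4}\,\pi(\eta)\pi(\bar\eta). \tag{10}$$

Fix a move, and apply Eq. (10) at its endpoint $\eta$ of smaller weight. The move and $\bar\eta$ determine $I\oplus F=\eta\oplus\bar\eta$, then $Q$, and then $I$ and $F$. Summing over $\bar\eta$ shows that the paths through this move have total weight $\sum\pi(I)\pi(F)\le\mu^{-4}\pi(\eta)$. This is $2m\mu^{-4}$ times the stationary flow.

Paths have length at most $m$, so the canonical path inequality [14] bounds the relaxation time by $2m^2\mu^{-4}$. The chain holds with probability at least $1/2$. On a graph with $N$ vertices the empty set has probability at least $\mu^N2^{-m}$. Starting from it, $O\big(m^2\mu^{-4}[m+N\ln(1/\mu)+\ln(1/\delta)]\big)$ steps therefore suffice.

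To estimate $\Xi$, delete the edges one at a time. The last graph has $\Xi=\mu_R$. Deleting $e$ multiplies $\Xi$ by $\Pr(e\notin\eta)$. Removing $e$ from a set $\eta$ multiplies its weight by at least $\mu^2$, so this probability is at least $\mu^2/2$. By Hoeffding's inequality, polynomially many samples determine each of the $m$ ratios to within a factor $e^{\pm\delta/m}$, with failure probability at most $\delta/m$. ∎

### C. Computation of the Boltzmann Weights

The lemma requires a nonzero field, which we can add at negligible cost in accuracy. The algorithm for accuracy $\delta\in(0,1)$ is as follows.

1. Increase every $h_i$ by $h_*=\delta/(16nt)$.
2. Draw $M=\lceil128/\delta^2\rceil$ independent sets $A_a$ from $P$, each to within $1/(16M)$ in total variation.
3. For each $a\le b$, estimate $\Xi_{A_aA_b}$ to within a factor $e^{\pm\delta/16}$, with failure probability at most $1/(16M^2)$.
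4. Form $\hat O$, and compute the eigenvalues of $\hat O/M$ to within $\delta/4$.

Step 1 changes $e^U$ by a commuting factor between $e^{-nh_*}$ and $e^{nh_*}$. By the min-max principle applied to $V^{1/2}e^UV^{1/2}$, each $\lambda_j$ changes by a factor in the same range. Each $p_j$ thus changes by at most $e^{\delta/8}-1\le\delta/4$.

By Eq. (5) and Markov's inequality, $\|\rho_M-\rho\|_{\rm HS}\le\delta/4$ except with probability $1/8$. The imperfect sampling in step 2 and the possible failures in step 3 each add at most $1/16$ to this probability. When step 3 succeeds, every overlap is correct to within a factor $e^{\pm\delta/8}$, so that $\delta'\le\delta/4$.

Equation (7) now gives a total error of at most $\delta$, with probability at least $3/4$. Taking, for each $j$, the median of $O(\ln(2/\alpha))$ independent runs reduces the failure probability to $\alpha$. Since $\mu\ge\tanh h_*$, the lemma yields the following result.

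**Proposition 1.** *For every matrix (1) and every $t\ge3$, all the weights $p_j(t)$ can be estimated simultaneously to within $\delta$, with probability at least $1-\alpha$, in time $\mathrm{poly}\big(n,t,1/\delta,\ln(1/\alpha)\big)$.*

## IV. The Projection Time

Proposition 1 resolves a level only if its Boltzmann weight is not too small. At large $t$ the weight is small because of the factor $e^{-t\Delta_j}$. At small $t$ it is small because exponentially many states compete. We now show that there is a suitable time in between.

The weight $p_0(t)$ increases with $t$. Let $t_*$ be the least even $t\ge4$ for which $p_0(t)\ge0.85$.

**Proposition 2.**

*(a) If all $h_i=0$, then $t_*\le4+2\xi\ln(7n^3)$.*

*(b) If all $h_i\ge h>0$, then $t_*\le4+\ln(4n^2)/\ln\cosh h$.*

The proof occupies the rest of this section.

### A. Two Replicas

Let $Z(t)=\mathrm{Tr}\,T^t$ be the partition function on a ring of $t=2r$ slices, with $r\ge2$. Then

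$$p_0(t)\ge\sum_jp_j(t)^2=Z(2t)/Z(t)^2. \tag{11}$$

The denominator describes two independent replicas $\sigma$ and $\sigma'$ of the ring. The numerator describes the same two replicas with their closing bonds crossed.

Introduce the duplicate variables $u=(\sigma+\sigma')/2$ and $q=(\sigma-\sigma')/2$ [15]. An ordinary bond and a crossed bond contribute, respectively,

$$\sigma_a\sigma_b+\sigma_a'\sigma_b'=2(u_au_b+q_aq_b),\qquad \sigma_a\sigma_b'+\sigma_a'\sigma_b=2(u_au_b-q_aq_b).$$

The fields couple only to $u$. Fix $u$. Then $q=\pm1$ where $u=0$, and $q=0$ elsewhere. The variables $q$ form a zero-field ferromagnet with doubled couplings, and crossing reverses the sign of its closing bonds.

For each bond of this ferromagnet we use the Fortuin–Kasteleyn expansion

$$e^{\pm2Jq_aq_b}=e^{-2J}\big[1+(e^{4J}-1)\,\delta_{q_a,\pm q_b}\big],$$

and call the bond open if the second term is chosen. Without crossing, the sum over $q$ gives a factor 2 for each cluster of open bonds. With crossing it gives the same result, unless some open cycle contains an odd number of closing bonds, in which case it gives zero. This property of reversed bonds is familiar from the boundary-flip algorithm [16].

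It follows that $1-Z(2t)/Z(t)^2$ is the probability of such a cycle in the uncrossed system. The cycle has nonzero winding number, so it connects slice $0$ to slice $r$. The probability that two sites $a$ and $b$ are connected by open bonds is

$$\langle q_aq_b\rangle=\tfrac12\mathrm{Cov}(\sigma_a,\sigma_b).$$

A union bound and Eq. (11) give

$$1-p_0(2r)\le\tfrac12\sum_{a\in\text{slice }0}\ \sum_{b\in\text{slice }r}\mathrm{Cov}(\sigma_a,\sigma_b). \tag{12}$$

### B. Zero Field

The covariances in Eq. (12) refer to the ring. They involve all the excited states, so the gap alone does not bound them. To open the ring we use the Simon–Lieb inequality [17]. For a zero-field ferromagnet, a set of sites $C$, and sites $a\in C$ and $b\notin C$, it states that

$$\langle\sigma_a\sigma_b\rangle\le\sum_{c\in C,\ c'\notin C}\tanh(J_{cc'})\,\langle\sigma_a\sigma_c\rangle_C\,\langle\sigma_{c'}\sigma_b\rangle .$$

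Here $\langle\cdot\rangle_C$ is the average with all bonds leaving $C$ removed.

Take for $C$ the ring without slice $r$. This is an open slab, and exactly one bond leaves each of the $2n$ sites in its outer slices $\pm(r-1)$. Hence

$$1-p_0(2r)\le n^3\max_{a,c}\langle\sigma_a\sigma_c\rangle_C, \tag{13}$$

where $a$ lies in slice $0$ and $c$ in an outer slice.

By Griffiths' inequality, correlations increase when bonds are added, so we may replace the slab by the infinite cylinder. There the correlation has the form $\langle\psi_0|s_i(T/\lambda_0)^{r-1}s_k|\psi_0\rangle$, where $\psi_0$ is the normalized dominant eigenvector of $T$. By spin-flip symmetry, $s_i\psi_0$ and $s_k\psi_0$ are unit vectors orthogonal to $\psi_0$. The correlation is therefore at most $e^{-(r-1)/\xi}$, and

$$1-p_0(2r)\le n^3e^{-(r-1)/\xi}. \tag{14}$$

Choosing $r=1+\lceil\xi\ln(7n^3)\rceil$ makes the right-hand side at most $1/7<0.15$. This proves part (a).

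The same bound controls the density of states. Since $\sum_je^{-t_*\Delta_j}\le1/0.85$, the number of levels not exceeding $\kappa\Delta_1$ is at most $e^{t_*\kappa\Delta_1}/0.85$. For $\xi\ge1$ and $\kappa\ge1$ this gives

$$\#\{j:\Delta_j\le\kappa\Delta_1\}\le\frac{e^{4\kappa}(7n^3)^{2\kappa}}{0.85}\le(4n)^{6\kappa}. \tag{15}$$

### C. Nonzero Field

In a field, the covariances in Eq. (12) decay exponentially on any graph. This is known [18], and we include a short derivation with an explicit rate.

Represent the fields by bonds to a ghost spin. A *current* assigns an integer $k_e\ge0$ to every bond, and has weight $\prod_eJ_e^{k_e}/k_e!$. Take two independent currents. The first is conditioned to have odd total at exactly the sites $a$ and $b$, and the second to have even total everywhere. The switching lemma [19] gives

$$\mathrm{Cov}(\sigma_a,\sigma_b)=\langle\sigma_a\sigma_b\rangle\,\Pr(a\text{ is not connected to the ghost}),$$

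where connections use the bonds on which at least one current is nonzero.

Condition on the parities of all the integers. They then become independent, and each one on a ghost bond vanishes with probability at most $1/\cosh h$. The odd bonds of the first current contain a path from $a$ to $b$. If this path visits the ghost, then $a$ is connected to it. Otherwise the path has more than $r$ sites, and $a$ can avoid the ghost only if both currents vanish on the ghost bonds of all these sites.

The covariance is therefore at most $(\cosh h)^{-2r}$. Equation (12) becomes

$$1-p_0(t)\le\tfrac12n^2(\cosh h)^{-t}.$$

The right-hand side is at most $1/8$ once $t\ge\ln(4n^2)/\ln\cosh h$, which proves part (b). ∎

## V. Excited States

### A. The Complete Algorithm

We now prove Theorem 1. The algorithm needs no advance knowledge of the spectrum. It calls the procedure of Proposition 1 repeatedly and allows the $k$th call a failure probability $\alpha/[k(k+1)]$. With probability at least $1-\alpha$ all calls succeed, and we argue on this event.

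1. For $t=4,8,16,\dots$, estimate $p_0(t)$ to within $0.05$. Stop at the first $t$ with $\hat p_0\ge0.8$.
2. At this $t$, estimate the weights to within $\delta=\frac12,\frac14,\dots$. Stop at the first $\delta$ with $\hat p_j\ge6\delta/\epsilon$.
3. Return $\hat\Delta_i=t^{-1}\ln(\hat p_0/\hat p_i)$ for $i=1,\dots,j$.

Step 1 stops at some $t<2t_*$, with $p_0(t)\ge3/4$. Hence $e^{-t\Delta_1}=p_1/p_0\le1/3$, and so $t\Delta_1>1$.

When step 2 stops, we have $p_i\ge p_j\ge5\delta/\epsilon$ for every $i\le j$. All these weights then have relative error at most $\epsilon/5$, and their logarithms have error at most $\epsilon/4$. It follows that

$$|\hat\Delta_i-\Delta_i|\le\frac{\epsilon}{2t}\le\frac{\epsilon\Delta_1}{2}. \tag{16}$$

Step 2 stops at the latest when $\delta\le\epsilon p_j/7$, and $p_j\ge\frac34e^{-2t_*\Delta_j}$. For every matrix of the form (1), the running time is therefore

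$$\mathrm{poly}\big(n,\ t_*,\ e^{t_*\Delta_j},\ 1/\epsilon,\ \ln(1/\alpha)\big). \tag{17}$$

Proposition 2 bounds $t_*$. It also bounds $e^{t_*\Delta_j}$, by $e^{4\Delta_j}(7n^3)^{2\Delta_j/\Delta_1}$ in zero field and by $e^{4\Delta_j}(4n^2)^{\Delta_j/\ln\cosh h}$ in a field. This proves parts (a) and (b).

The factor $e^{t_*\Delta_j}$ is the exponential growth of the noise discussed in Ref. [1]. It is harmless here because there is no projection bias to remove. The projection time is set by the density of states alone and does not increase with the required accuracy.

### B. The Critical Point

For the last statement of Theorem 1, let all bonds have the same coupling $K\le K_c$, and let $n=L^{d-1}$. The slab $C$ in Eq. (13) is a subgraph of $\mathbb Z^d$. By Griffiths' inequality, its correlations are at most those of the infinite lattice at $K_c$ with free boundary conditions.

The latter are $O(r^{-1/4})$ at distance $r$ for $d=2$, and $O(r^{2-d})$ for $d\ge3$ [20]. Equation (13) thus gives $p_0(2r)\ge3/4$ for some $r=O(n^{12})$. As in Sec. V A, this implies $\xi\le2r$, so that $\xi$ is polynomial in $L$.

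In the other direction, Griffiths' inequality bounds the correlation along a column of the infinite cylinder from below by $(\tanh K)^r$. It is also at most $e^{-r\Delta_1}$. Hence $e^{\Delta_j}\le(\coth K)^\kappa$, which is a constant. Part (a) now gives the claim. ∎

### C. Quantum Systems

To prove Theorem 2, let $U=\sum_{i<j}J_{ij}Z_iZ_j$ and consider

$$T_\tau=e^{\tau U/2}\,e^{\tau\sum_i\Gamma_iX_i}\,e^{\tau U/2}.$$

Up to a constant, this is a zero-field transfer matrix (1), with couplings $\tau J_{ij}$ and with $e^{-2K_i}=\tanh(\tau\Gamma_i)$.

Suppose that $\tau\Lambda\le1$. Both $T_\tau$ and $e^{-\tau\mathcal H}$ differ from $1-\tau\mathcal H$ by at most $e^{\tau\Lambda}-1-\tau\Lambda\le\tau^2\Lambda^2$ in norm. All their eigenvalues are at least $1/e$. Weyl's inequality gives $|\ln\lambda_j+\tau E_j|\le6\tau^2\Lambda^2$, and so

$$\big|\Delta_j/\tau-(E_j-E_0)\big|\le12\,\tau\Lambda^2. \tag{18}$$

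As $\tau\to0$ we have $\xi\to\infty$, and the ratios of the levels converge to those of $\mathcal H$. Applying Eq. (15) with any $\kappa'>\kappa$, and then letting $\kappa'$ decrease to $\kappa$, proves the bound on the number of eigenvalues.

For the algorithm take $\tau=\epsilon\gamma_0/(48\Lambda^2)$. Since $\gamma\le2\Lambda$, we have $\tau\Lambda\le1/24$. The error in Eq. (18) is at most $\epsilon\gamma/4$. Hence

$$\tfrac34\tau\gamma\le\Delta_1\le\tfrac54\tau\gamma,\qquad \Delta_j\le2\kappa\Delta_1,\qquad 1\le\xi\le\frac{64\Lambda^2}{\epsilon\gamma_0^2}.$$

Theorem 1(a) then gives the stated running time. By Eqs. (16) and (18), the total error of $\hat\Delta_i/\tau$ is at most $\frac58\epsilon\gamma+\frac14\epsilon\gamma<\epsilon\gamma$. ∎

## VI. Closing Comments

For ferromagnets, the low-lying excited levels can be computed in polynomial time, as the dominant eigenvalue can. The choice of trial states is replaced by a sampling rule, and the accuracy is guaranteed even for degenerate or closely spaced levels.

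The result concerns computational complexity. The polynomials have high degree, largely because of the factor $\mu^{-4}$ in the relaxation time, and we report no simulations. When accurate trial states are available, the methods of Ref. [1] should remain much faster in practice. We have not treated frustrated systems or the Markov matrices considered there.

In the ordered phase at zero field, $\xi$ is exponentially large and Theorem 1(a) gives no useful bound. Proposition 1 still determines every level whose Boltzmann weight is at least inverse-polynomial at some polynomial $t$, but we have no general bound on these weights.

In a field, it is natural to ask whether Proposition 2(b) can be replaced by a bound in terms of the gap alone. If longitudinal fields are added to Eq. (2) and $\Gamma_i\to0$, the excitation energies become twice the weights of cuts in a graph with a ghost vertex. Karger's theorem [21] bounds the number of cuts within a factor $\kappa$ of the minimum by $n^{O(\kappa)}$, in analogy with Eq. (15). Whether this bound persists when both kinds of field are present is left open.

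## References

[1] M. P. Nightingale and C. J. Umrigar, *Monte Carlo Eigenvalue Methods in Quantum Mechanics and Statistical Mechanics*, Adv. Chem. Phys. **105**, Chap. 4; arXiv:cond-mat/9804288.

[2] D. M. Ceperley and B. Bernu, J. Chem. Phys. **89**, 6316 (1988).

[3] M. Lüscher and U. Wolff, Nucl. Phys. B **339**, 222 (1990).

[4] M. L. Wagman, arXiv:2406.20009; R. Abbott, D. C. Hackett, G. T. Fleming, D. A. Pefkou and M. L. Wagman, arXiv:2503.17357.

[5] *Estimating the excited states of positive integral operators with Feynman–Kac particle models*, arXiv:2612.35950.

[6] M. Jerrum and A. Sinclair, SIAM J. Comput. **22**, 1087 (1993).

[7] S. Bravyi, Quantum Inf. Comput. **15**, 1122 (2015); S. Bravyi and D. Gosset, Phys. Rev. Lett. **119**, 100503 (2017).

[8] L. A. Goldberg and M. Jerrum, *Approximating pairwise correlations in the Ising model*, ACM Trans. Comput. Theory **11** (2019).

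[9] S. P. Jordan, D. Gosset and P. J. Love, Phys. Rev. A **81**, 032331 (2010).

[10] H. Jirari, H. Kröger, X. Q. Luo and K. J. M. Moriarty, Phys. Lett. A **258**, 6 (1999); C. Q. Huang, H. Kröger, X. Q. Luo and K. J. M. Moriarty, Phys. Lett. A **299**, 483 (2002).

[11] S. R. White, Phys. Rev. Lett. **102**, 190601 (2009).

[12] V. Koltchinskii and E. Giné, Bernoulli **6**, 113 (2000).

[13] C. McQuillan, *Approximating Holant problems by winding*, arXiv:1301.2880.

[14] A. Sinclair, Combin. Probab. Comput. **1**, 351 (1992).

[15] J. L. Lebowitz, Commun. Math. Phys. **35**, 87 (1974).

[16] M. Hasenbusch, J. Phys. I France **3**, 753 (1993).

[17] B. Simon, Commun. Math. Phys. **77**, 111 (1980); E. H. Lieb, *ibid.* **77**, 127 (1980). For the form used here see H. Duminil-Copin and V. Tassion, *ibid.* **343**, 725 (2016).

[18] J. L. Lebowitz and O. Penrose, Commun. Math. Phys. **11**, 99 (1968); S. Ott, *ibid.* **374**, 1361 (2020).

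[19] R. B. Griffiths, C. A. Hurst and S. Sherman, J. Math. Phys. **11**, 790 (1970); M. Aizenman, Commun. Math. Phys. **86**, 1 (1982).

[20] T. T. Wu, Phys. Rev. **149**, 380 (1966); J. Fröhlich, B. Simon and T. Spencer, Commun. Math. Phys. **50**, 79 (1976); A. Messager and S. Miracle-Solé, J. Stat. Phys. **17**, 245 (1977).

[21] D. R. Karger, in *Proceedings of the Fourth ACM-SIAM Symposium on Discrete Algorithms* (1993), p. 21.
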